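# The irreducible characters of $E_8(q)$ at arbitrary elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hetz determined the values of the unipotent characters of $E_8(q)$ at unipotent elements, by fixing those scalars between almost characters and character sheaves that affect these values. We fix all the remaining scalars. For every prime power $q$ this gives a formula for every irreducible character of $E_8(q)$ at every element, in terms of explicitly normalised generalised Green functions.

## 1. Introduction

Let $G$ be simple of type $E_8$ over $\overline{\mathbb F}_p$, with Frobenius map $F$ and $G^F=E_8(q)$. Fix an $F$-stable maximal torus and Borel subgroup $T\subset B=TU$, and let $W$ be the Weyl group. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ and take $q^{1/2}>0$.

### Previous results

The irreducible characters of $G^F$ are explicit combinations of Lusztig's almost characters [L84a]. By Shoji [S95], each almost character is a scalar multiple of the characteristic function of a character sheaf. Computing character values requires these scalars.

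- Hetz [H23] determined the unipotent characters of $G^F$ at unipotent elements. Of the 54 unipotent character sheaves outside the principal series, this covers 1, 5, 15, 34 for $p\ge7$, $p=5$, $p=3$, $p=2$ respectively. Of the 13 cuspidal ones it covers 1, 5, 3, 5.
- Geck [G21] completed the scalars of the cuspidal unipotent character sheaves in types $G_2,F_4,E_6,E_7$, and listed $E_8$ as open. In [G24] he treated the full character tables of the adjoint groups of types $E_6$ and ${}^2E_6$.
- The Green functions are known, the last cases being due to Lübeck [Lü]. The generalised Green functions are computable by Lübeck–Shoji [LS], except possibly on one unipotent class in type $E_7$.

We remove both restrictions in Hetz's theorem: neither the element nor the character has to be unipotent. To my knowledge, the theorems below are new beyond the cases just listed and the classical Deligne–Lusztig character formula.

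### The cuspidal almost characters

Write $\rho_x$ and $R_x$ for the unipotent character and almost character with label $x$. For cuspidal $\rho_x$, let $\Sigma_x$ be the conjugacy class supporting $R_x$. Let $w_x\in W$ have the characteristic polynomial below and minimal length $d_x$ in its class. The last column is for orientation only.

| $\rho_x$ | $w_x$ | $d_x$ | $su\in\Sigma_x$ for $p\ge7$: $C_G(s)$; $u$ |
|---|---|---|---|
| $E_8[\zeta^j]$, $1\le j\le4$ | $\Phi_{30}$ | 8 | $A_4A_4$; regular |
| $E_8[-\theta^{\pm1}]$ | $\Phi_{30}$ | 8 | $A_5A_2A_1$; regular |
| $E_8[\pm i]$ | $\Phi_{24}$ | 10 | $D_5A_3$; $(7,3)\times$ regular |
| $E_8[\theta^{\pm1}]$ | $\Phi_6\Phi_{18}$ | 14 | $E_6A_2$; $E_6(a_3)\times$ regular |
| $E_8^{I}[1]$ | $\Phi_{12}^2$ | 20 | $D_8$; $(7,5,3,1)$ |
| $E_8[-1]$ | $\Phi_6^2\Phi_{12}$ | 22 | $E_7A_1$; $E_7(a_5)\times$ regular |
| $E_8^{II}[1]$ | $\Phi_6^4$ | 40 | $E_8$; $E_8(a_7)$ |

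**Theorem A.** *For every $q$ and each of these 13 labels, exactly one $G^F$-class in $\Sigma_x^F$ meets $B^Fw_xB^F$. If $g$ lies in this class, then*
$$R_x(g_a)=q^{d_x/2}\varsigma_x(a)\qquad(a\in C_G(g)/C_G(g)^\circ).$$
*Here $g_a$ is $g$ twisted by $a$, and $\varsigma_x$ is the linear character defining the cuspidal local system. Thus all 13 scalars equal $1$.*

### The other unipotent almost characters

The remaining unipotent characters lie in six Harish-Chandra series, which we call *types*:
$$\lambda\in\{1,\ D_4,\ E_6[\theta],\ E_6[\theta^2],\ E_7[\xi],\ E_7[-\xi]\}.$$
Let $L_J$ be the standard Levi subgroup of the series. The group $\mathcal W=N_G(L_J)/L_J$ has type $E_8$, $F_4$, $G_2$ or $A_1$. For $E\in\operatorname{Irr}\mathcal W$, let $R_{\lambda,E}$ be the almost character with the same label as the unipotent character $\rho_{\lambda,E}$.

Each conjugate $L$ of $L_J$ carries a cuspidal pair $(\Sigma,\mathcal E)$ attached to $\lambda$. Put $D=L/[L,L]$. The fibres $\Sigma_t$ of $\Sigma\to D$ are regular conjugacy classes of $L$; see (F2). Fix a Coxeter element $c$, and let $S\subset BcB$ be Steinberg's cross-section.

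Suppose $L$ is $F$-stable and $t\in D^F$. Let $s_t$ be the semisimple part of an element of $\Sigma_t^F$. Then $\mathcal E$ gives a cuspidal local system on the regular unipotent class of $C_L(s_t)$. This defines a generalised Green function $Q_t$ of $C_G(s_t)$, up to a scalar.

There is a regular unipotent element $u_t\in C_G(s_t)^F$, unique up to conjugacy in that group, such that $s_tu_t$ is $G^F$-conjugate into $S$. We normalise $Q_t$ by
$$Q_t(u_t)=1.$$
This is possible by Step 1 of §5. Put $\Gamma_t(g)=Q_t(u)$ if $g$ is $G^F$-conjugate to $s_tu$ with $u\in C_G(s_t)^F$ unipotent, and $\Gamma_t(g)=0$ otherwise. For $\vartheta\in\operatorname{Irr}(D^F)$ define
$$\Theta_{L,\lambda}(\vartheta)=q^{|J|/2}\sum_{t\in D^F}\vartheta(t)\,\Gamma_t .$$

**Theorem B.** *Let $L_z$ be $L_J$ twisted by $z\in\mathcal W$. For all $q$, $\lambda$ and $E$, we have on the whole of $G^F$*
$$R_{\lambda,E}=\frac1{|\mathcal W|}\sum_{z\in\mathcal W}E(z)\,\Theta_{L_z,\lambda}(1).$$

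By Lusztig's Fourier transform, Theorems A and B give all 166 unipotent characters at all elements.

### The non-unipotent characters

Identify $G$ with its dual group. Let $1\ne s\in G^F$ be semisimple and put $H=C_G(s)$. An $F$-stable Levi subgroup $L$ of $H$ of type $\varnothing$, $D_4$, $E_6$ or $E_7$ is a Levi subgroup of $G$. Duality attaches to $s\in Z(L)^F$ a character $\hat s$ of $D^F$. Define the unipotent class function
$$f_{L,\lambda}=\begin{cases}{}^*R_L^G(R_{\lambda,1})&\text{if } L\text{ is not of type }E_7,\\ \varepsilon_G\varepsilon_L\,R^L_\lambda&\text{if } L\text{ is of type }E_7.\end{cases}$$
Here $R^L_\lambda$ is the cuspidal almost character of $L^F$ labelled by $\lambda$, and $\varepsilon_L=(-1)^{\mathbb F_q\text{-rank of }L}$.

**Theorem C.** *For every $q$, the irreducible characters in the Lusztig series of $s$ are exactly the functions*
$$\rho_{s,\psi}=\varepsilon_G\varepsilon_H\sum_{(L,\lambda)}\frac{\langle\psi,R_L^Hf_{L,\lambda}\rangle}{|N_{H^F}(L)/L^F|}\,\Theta_{L,\lambda}(\hat s),$$
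*one for each unipotent character $\psi$ of $H^F$. The sum runs over the pairs above, up to $H^F$-conjugacy.*

The coefficients involve only Lusztig induction of unipotent characters, which is known [BMM, KM].

**Scope.** These formulas contain no undetermined scalars. As with the Deligne–Lusztig formula, their numerical evaluation takes the (generalised) Green functions of centralisers as input. I do not recompute those functions, and I do not settle the class in type $E_7$ left open in [LS].

**Sources of the method.** The use of Ree's formula follows Geck and Hetz. Normalising by Steinberg's cross-section and Lusztig's "$C$-small" classes follows [G21]. Using all powers of $F$ together with the Hecke algebra follows Shoji [S07]. The integrality arguments in §6 are in the spirit of [BMM].

## 2. Quoted results

Intersection complexes are shifted so that they lie generically in degree $0$. By [L12], the results of [L85] used here hold in every characteristic.

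**(F1) Character sheaves and almost characters** ([L85, 23.1, 25.2], [S95]; see also [L15, §3], [H22, §3]). For a group with connected centre, the normalised characteristic functions of the $F$-stable character sheaves form an orthonormal basis of the class functions. They equal the almost characters up to scalars of modulus $1$.

In the split case, the sheaf $A_x$ matching $R_x$ does not change when $F$ is replaced by a power. It is cuspidal exactly when $\rho_x$ is. For fixed $\lambda$, the $R_{\lambda,E}$ match, in some order, the constituents of the complex induced from $(\Sigma,\mathcal E)$.

Let $\mathcal L$ be a Kummer local system on $T$, with stabiliser $W_{\mathcal L}$. For $w\in W_{\mathcal L}$, the coefficient of $A_x$ in the Grothendieck class of Lusztig's complex $K_w^{\mathcal L}$ is
$$\sum_{\phi\in\operatorname{Irr}W_{\mathcal L}}\{x,x_\phi\}\,\phi(w),\tag{1}$$
where $\{\,,\}$ is the Fourier pairing.

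An element $g$ acts on the stalk of a character sheaf at $g$ by a scalar independent of $g$. For the six types these scalars are $1,-1,\theta^{\pm1},\pm i$. Among the cuspidal sheaves on $G$, only those labelled $E_8[\pm i]$ have scalar $\pm i$.

**(F2) Cuspidal sheaves** ([L85, §§19–21], [S95], [L12]; tabulated in [DLM]). The 13 cuspidal character sheaves on $G$ are extensions by zero of rank one local systems on conjugacy classes. In every characteristic the codimensions of these classes are $8$ (six times), $10,10,14,14,20,22,40$.

Let $L$ have type $D_4$, $E_6$ or $E_7$. Let $s_0\in[L,L]$ be the element of order $2$, $3$ or $4$ attached to the branch node of the extended Dynkin diagram. Take $s_0=1$ if $p$ divides that order. Let $C_0$ be the regular class of $[L,L]$ with semisimple part $s_0$.

The cuspidal unipotent character sheaves on $L$ are extensions by zero of rank one local systems $\mathcal E$ on $\Sigma=Z(L)C_0$. They come from the adjoint quotient and are $N_G(L)$-stable. All diagram automorphisms fix the branch node, so multiplication by $Z([L,L])$ preserves $C_0$. Hence each $\Sigma_t$ is a single class.

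**(F3) Induction** ([L84b, §§3–4], [L85, §§8, 10]). Put $\Sigma_{\rm reg}=\{g\in\Sigma:C_G(g_s)\subset L\}$. Let $\pi:\tilde Y=G\times^L\Sigma_{\rm reg}\to Y\subset G$ be the conjugation map onto its image. It is a Galois covering with group $\mathcal W$. The induced complex is $K=\mathrm{IC}(\overline Y,\pi_*\tilde{\mathcal E})$.

A Frobenius structure on $\mathcal E$ gives one on $K$, and $\chi_K=R_L^G(\chi_{\mathcal E})$. This comparison theorem holds for all cuspidal data. It is due to Lusztig [L90] for large $q$, and to Shoji [S95, S96] for all $q$ when the centre is connected; see [G26, 3.4].

**(F4) Ree's formula** (see [H23, §3]). Let $m_w(g)$ be the number of cosets $hB^F\subset G^F$ with $h^{-1}gh\in BwB$. Then $m_w=\sum_\phi\phi_q(T_w)\rho_\phi$, where $\phi_q$ is the Hecke algebra character attached to $\phi\in\operatorname{Irr}W$. Consequently
$$\langle\chi,m_w\rangle=\frac1{|B^F|}\sum_{g\in(BwB)^F}\chi(g),\qquad
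\langle R_x,m_w\rangle=\Delta(x)\Big\langle\rho_x,\sum_\phi\phi_q(T_w)R_\phi\Big\rangle.\tag{2}$$
Here $\Delta(x)=-1$ for the two $E_7$ types and $\Delta(x)=1$ otherwise.

The second expression in (2) is a real polynomial in $v=q^{1/2}$. Its value at $v=1$ is $\Delta(x)\langle\rho_x,R_w\rangle$, where $R_w$ is the Deligne–Lusztig character. For $w$ of minimal length in its class, $m_w$ depends only on that class [GP, 8.2.6].

We need two sets of known multiplicities. First, $\langle\rho_x,R_{w_x}\rangle=1$ for the 13 cuspidal characters [L02, §2]. Second, Lusztig's decomposition of $R_c$ [L76, §§6–7] and the formula $\phi_q(T_c)=\phi(c)q^{(2N-a_\phi-A_\phi)/h}$ [GP, §9.2] give
$$\langle R^{L_J}_\lambda,m^{L_J}_{c_J}\rangle=q^{|J|/2},\qquad
\langle R_{\lambda,E},m_c\rangle=q^{|J|/2}\sum_{i=0}^r(-1)^iq^{r-i}\langle E,\Lambda^i\rangle.\tag{3}$$
Here $c_J$ is a Coxeter element of $W_J$, $r=8-|J|$, and $\Lambda^i$ is the $i$-th exterior power of the reflection character of $\mathcal W$.

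**(F5) The cross-section** ([St, 1.4, 8.9], [HL]). The variety $S$ maps isomorphically onto $T/W$. It consists of one element from each regular class. Conjugation gives an isomorphism $U\times S\to U\dot cU$. Since $\det(1-c)=1$, it also gives an isomorphism $B\times S\to BcB$. Thus
$$\langle\chi,m_c\rangle=\sum_{y\in S^F}\chi(y).\tag{4}$$

## 3. Two lemmas

Each class in the table is elliptic and satisfies $\det(1-w)=1$. By Geck–Michel [GP, §4.3], it contains a minimal length element $w$ such that a power of $w$ in the braid monoid is left divisible by the longest element $w_0$. Every Coxeter element has this property. The first lemma is essentially due to Lusztig [L11, §5].

**Lemma 1.** *For such $w$, the group $B$ acts on $BwB$ by conjugation with trivial stabilisers, and the conjugation map $G\times BwB\to G$ is smooth.*

*Proof.* Let $g\in BwB$. Put $Z=C_G(g)\cap B$ and $V=\mathfrak b+(1-\operatorname{Ad}g)\mathfrak g$. Call a Borel subgroup *admissible* if it contains $Z$ and its Lie algebra lies in $V$. All the groups $g^iBg^{-i}$ are admissible, and consecutive ones are in relative position $w$.

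A Borel subgroup on a minimal gallery from $B'$ to $B''$ contains $B'\cap B''$, and its Lie algebra lies in $\mathfrak b'+\mathfrak b''$. So the sequence $g^iBg^{-i}$ refines to a gallery of admissible Borel subgroups, and braid moves preserve admissibility. By the choice of $w$, some Borel subgroup opposite to $B$ is admissible.

Hence $V=\mathfrak g$, which proves smoothness. Also $Z$ lies in a torus, so it embeds in $B/U=T$. Since $Z$ commutes with $g\in BwB$, its image lies in $T^w=1$. ∎

By (F5), it follows that $G\times S\to G$ is smooth.

**Lemma 2.** *With $r=8-|J|$, we have ${}^*R_{L_J}^G(m_c)=(q-1)^r\,m^{L_J}_{c_J}$.*

*Proof.* Let $V$ be a module for the Hecke algebra of $W_J$. We must show that $T_c$ has trace $(q-1)^r\operatorname{tr}(T_{c_J},V)$ on the induced module $\bigoplus_dT_d\otimes V$. Here $d$ runs over the minimal coset representatives.

A simple generator $T_\sigma$ sends $T_d\otimes v$ to

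- $T_d\otimes T_{\sigma'}v$, if $\sigma d=d\sigma'$ with $\sigma'\in J$;
- $qT_{\sigma d}\otimes v+(q-1)T_d\otimes v$, if $\sigma d<d$;
- $T_{\sigma d}\otimes v$, otherwise.

A product of distinct simple reflections lies in the parabolic subgroup $dW_Jd^{-1}$ only if every factor does. So in a term contributing to the trace, no letter of $c$ moves the coset $dW_J$. The third case therefore never occurs for this $d$, which means that $d$ is the longest representative. For that $d$ the second case occurs $r$ times, and the other letters give a Coxeter element of $W_J$. ∎

## 4. Proof of Theorem A

By (F4) we may choose $w=w_x$ as in Lemma 1. Let $P(v)$ be the polynomial $\langle R_x,m_w\rangle$, so that $P(1)=1$. Put $X=\Sigma_x\cap BwB$ and $e_x=\operatorname{codim}\Sigma_x$.

Since $P(q^{n/2})\ne0$ for large $n$, formula (2) for $F^n$ shows that $X\ne\varnothing$. By Lemma 1, $X$ has pure dimension $\dim B+d_x-e_x$, and all its $B$-orbits have dimension $\dim B$. Thus $e_x\le d_x$.

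By (F2) and the table, $\sum_xe_x=\sum_xd_x$. Hence $e_x=d_x$ for every $x$, and $X$ is a union of finitely many $B$-orbits. Let $g_1,\dots,g_k$ represent them.

For sufficiently divisible $n$, the $g_j$ lie in $G^{F^n}$ and are conjugate in that group. As stabilisers are trivial, $X^{F^n}$ is the union of the $k$ free $B^{F^n}$-orbits of the $g_j$. Writing $R_x^{(n)}$ for the almost character of $G^{F^n}$, formula (2) gives
$$P(q^{n/2})=k\,R_x^{(n)}(g_1).$$
By (F1) and (F2), $|R_x^{(n)}(g_1)|=q^{nd_x/2}$. So $P(v)^2=k^2v^{2d_x}$ for infinitely many $v$, hence identically. Putting $v=1$ gives $k=1$ and $P(v)=v^{d_x}$.

Thus $X$ is a single $F$-stable $B$-orbit. By Lang's theorem, $X^F$ is a single free $B^F$-orbit. For $g\in X^F$, formula (2) now gives $R_x(g)=q^{d_x/2}$. This fixes the scalar. ∎

That $X$ is a single orbit was known for unipotent classes and in good characteristic [L10, L13], by computer calculations.

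## 5. Proof of Theorem B

For $\lambda=1$ the theorem is the Deligne–Lusztig character formula. So let $\lambda\ne1$. Centralisers of semisimple elements in $G$ and in its Levi subgroups are connected.

### Step 1. A local formula

Let $L$ be an $F$-stable conjugate of $L_J$. Give $\mathcal E$ a Frobenius structure whose characteristic function $\chi$ has modulus $1$ on $\Sigma^F$.

Apply (F3) and Lusztig's character formula [L85, 8.5], and collect its terms according to the $L^F$-class of the semisimple part. This writes $R_L^G(\vartheta\chi)$ as a sum over $t\in D^F$ of $\vartheta(t)$ times a generalised Green function for $C_L(s_t)\subset C_G(s_t)$.

A regular unipotent element lies in a unique parabolic subgroup of each type, and its image in the Levi quotient is regular. So the complex defining this Green function has a one-dimensional stalk at $u_t$. A power of $F$ stabilises the parabolic subgroup and acts on that stalk as on a stalk of $\mathcal E$. The value $\kappa_t$ of the Green function at $u_t$ therefore has modulus $1$. This justifies the normalisation of $Q_t$ and gives
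$$R_L^G(\vartheta\chi)=\sum_{t\in D^F}\vartheta(t)\kappa_t\Gamma_t,\qquad|\kappa_t|=1.\tag{5}$$
Each $\Gamma_t$ equals $1$ at one point of $S^F$ and vanishes at the others. By (4),
$$\langle R_L^G\chi,m_c\rangle=\sum_{t\in D^F}\kappa_t.\tag{6}$$

### Step 2. Restriction to the cross-section

Now let $L=L_J$. Choose the Frobenius structure $\varphi$ so that $q^{|J|/2}\chi=R^L_\lambda$. We ignore finite purely inseparable maps, which affect neither étale sheaves nor rational points. So we identify $D$ with $Z(L)/Z([L,L])$. Sending $t$ to the class of $ts_0$ defines a finite map $\nu:D\to T/W\cong S$.

Let $D_{\rm reg}$ be the image of $\Sigma_{\rm reg}$ in $D$, and put $\tilde Y_S=\pi^{-1}(S)$. The elements of $Y$ are regular in $G$, so the natural map $\tilde Y_S\to D_{\rm reg}$ is bijective. Since $G\times S\to G$ is smooth, $\tilde Y_S$ is smooth of pure dimension $r=\dim D$. By Zariski's main theorem we may identify $\tilde Y_S$ with $D_{\rm reg}$. Let $\mathcal F$ be the restriction of $\tilde{\mathcal E}$ to it.

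Apply (6) to $F^n$ and $\varphi^n$. By Lemma 2 and (3), its left side has modulus $(q^n-1)^r$. Its right side is a sum of $(q^n-1)^r$ numbers of modulus $1$. These numbers are therefore all equal.

For $t\in D_{\rm reg}^{F^n}$, the number $\kappa_t$ is the trace of Frobenius on $\mathcal F_t$. So $\mathcal F$ has constant trace function over every $\mathbb F_{q^n}$. By Chebotarev's theorem, $\mathcal F$ is geometrically constant.

Intersection complexes are compatible with smooth pullback and with finite direct image. Hence
$$K|_S\cong\nu_*\overline{\mathbb Q}_\ell.\tag{7}$$
Here $\varphi$ acts as a scalar $\alpha$ times the natural Frobenius structure. Summing traces over $S^F$ gives $\alpha(q-1)^r$. By (4), Lemma 2 and (3), this sum equals $(q-1)^r$. So $\alpha=1$.

### Step 3. The twisted Levi subgroups

For $z\in\mathcal W$ there is a unique isomorphism $z^*\tilde{\mathcal E}\cong\tilde{\mathcal E}$ that restricts to the identity of the constant sheaf on $\tilde Y_S$. By uniqueness, these isomorphisms define an action of $\mathcal W$ commuting with $\varphi$. Equivalently, they make $\mathcal E$ equivariant under $N_G(L)$. We obtain
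$$K=\bigoplus_{E\in\operatorname{Irr}\mathcal W} E\otimes A_E,$$
where the $A_E$ are pairwise distinct character sheaves. The isomorphism (7) is $\mathcal W$-equivariant.

Let $h_z$ be $q^{|J|/2}$ times the characteristic function on $L_z^F$ defined by $z\varphi$. By (F3) and [L85, 10.6],
$$R_{L_z}^Gh_z=q^{|J|/2}\chi_{K,z\varphi}=\sum_EE(z)\chi_E,\tag{8}$$
where $\chi_E$ is a normalised characteristic function of $A_E$.

By (7), the sum of $\chi_{K,z\varphi}$ over $S^F$ is $|D^{zF}|$. Comparing with (6) shows that every $\kappa_t$ for $L_z$ equals $1$. Therefore
$$R_{L_z}^G(\vartheta h_z)=\Theta_{L_z,\lambda}(\vartheta)\quad\text{for all }\vartheta.\tag{9}$$
So the right side of Theorem B is $\chi_E$. Since $|D^{zF}|=\det(q-z)$, we also obtain from (3) that
$$\langle\chi_E,m_c\rangle=\langle R_{\lambda,E},m_c\rangle.\tag{10}$$

### Step 4. Proof that $\chi_E=R_{\lambda,E}$

Let $M\supset L$ be a standard Levi subgroup, and put $\mathcal W_M=N_M(L)/L$. The same equivariant structure defines functions $\chi^M_{E'}$ on $M^F$ for $E'\in\operatorname{Irr}\mathcal W_M$. For $w\in W_M$ we have $m_w=R_M^Gm_w^M$, and
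$$\begin{aligned}\langle\chi_E,m_w\rangle&=\sum_{E'}\langle \operatorname{Res}E,E'\rangle\,\langle\chi^M_{E'},m^M_w\rangle,\\
\langle R_{\lambda,E},m_w\rangle&=\sum_{E'}\langle \operatorname{Res}E,E'\rangle\,\langle R^M_{\lambda,E'},m^M_w\rangle.\end{aligned}\tag{11}$$
The first line follows from (8), transitivity of induction, and the orthogonality of different series of character sheaves. The second follows from (2), the identity $R_M^GR_\phi=R_{\operatorname{Ind}\phi}$, and the Howlett–Lehrer comparison theorem.

By (F1), $\chi_E=\xi_ER_{\lambda,\iota E}$ for some permutation $\iota$ and scalars with $|\xi_E|=1$. Taking $M=L$ and $w=c_J$ in (11) gives $E(1)=\xi_E\cdot(\iota E)(1)$. Hence $\xi_E=1$. In the same way $\chi^M_{E'}=R^M_{\lambda,\iota_ME'}$ for a permutation $\iota_M$.

Let $M\ne G$. The families of $M$ have group $1$, $\mathfrak S_2$ or $\mathfrak S_3$, so each contains at most one label of type $\lambda$. The functions $w\mapsto\langle R^M_{\lambda,E'},m^M_w\rangle$ are therefore linearly independent. Then (11) gives
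$$\langle\operatorname{Res}\iota E,\iota_ME'\rangle=\langle\operatorname{Res}E,E'\rangle.$$

By (10) and (3), $\iota$ fixes every $\Lambda^i$. In particular $\iota(1)=1$, and so $\iota_M(1)=1$. Thus $E$ and $\iota E$ have fixed spaces of equal dimension under each standard parabolic subgroup of $\mathcal W$. They therefore agree at $1$, at the simple reflections, and at products of two commuting simple reflections.

These values separate the irreducible characters of $W(A_1)$ and of $W(F_4)$. They also separate those of $W(G_2)$, except for the two of degree $2$. One of these two is $\Lambda^1$, which $\iota$ fixes. Hence $\iota$ is the identity. ∎

By (8) and adjunction, it follows that $h_z={}^*R^G_{L_z}(R_{\lambda,1})$. So $h_z=f_{L_z,\lambda}$, except possibly for the non-split Levi subgroup of type $E_7$.

## 6. Proof of Theorem C

Let $V$ be the span of the unipotent characters of $H^F$. Identify it with the span of the Lusztig series of $s$, using $\varepsilon_G\varepsilon_H$ times Lusztig's Jordan decomposition [L84a, 4.23].

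Fix $\lambda$. The relevant Levi subgroups $L_z$ of $H$ are indexed by a coset of $\mathcal W_s=N_H(L)/L$. This group is the stabiliser in $\mathcal W$ of the Kummer local system $\mathcal L$ on $D$ attached to $s$. Make $\mathcal L$ equivariant by requiring the action on its stalk at $1$ to be trivial. Decomposing the induced complexes as in (8), and using (9), gives
$$\Theta_{L_z,\lambda}(\hat s)=\sum_E\tilde E(z)\chi^G_E,\qquad R^H_{L_z}h_z=\sum_E\tilde E(z)\chi^H_E.\tag{12}$$
Here $E$ runs over the irreducible characters of $\mathcal W_s$ stable under the coset, and $\tilde E$ is an extension of $E$ to the coset. The $\chi_E^G$ and $\chi_E^H$ are normalised characteristic functions of distinct character sheaves.

By (F1) for the adjoint group of $H$, the functions $R_L^Hf_{L,\lambda}$ form an orthogonal basis of $V$, with squared norms $|N_{H^F}(L)/L^F|$. Define $\Psi:V\to V$ by
$$\Psi(R_L^Hf_{L,\lambda})=\Theta_{L,\lambda}(\hat s).$$
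We must show that $\Psi$ permutes the unipotent characters.

Call the family of $E_7$ containing $\phi_{512,11}$ *exceptional*. Let $R_+,R_-$ be its two non-uniform almost characters. For non-split $L$ of type $E_7$, write the corresponding functions $h_z$ as $\eta_\pm R_\pm$, with $|\eta_\pm|=1$.

The virtual character ${}^*R_L^G(\rho_{\phi_{4096,11}})$ has non-uniform part $\frac12(\eta_+R_++\eta_-R_-)$. Since $R_+\pm R_-$ are virtual characters, $\frac12(\eta_+\pm\eta_-)\in\mathbb Z$. Complex conjugation interchanges the two types, so
$$\eta_+=\eta_-\in\{1,-1\}.\tag{13}$$
Thus replacing $h_z$ by $f_{L_z,\lambda}$ in (12) at most permutes the $\chi^H_E$ up to sign. We obtain three properties.

- **(a)** $\Psi$ fixes all uniform functions. This is the defining property of the Jordan decomposition.
- **(b)** $\Psi$ is unitary and permutes the almost characters up to scalars. This follows from (12) and (F1).
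- **(c)** Let $N\subset H$ be an $F$-stable Levi subgroup of $G$, and let $\psi'$ be a unipotent character of $N^F$ outside the exceptional family. Then $\Psi(R_N^H\psi')=R_N^G(\hat s\psi')$, which is a virtual character. This follows from (9) and transitivity.

The root system of $H$ is given by a proper subdiagram of the extended Dynkin diagram. If all its components have type $A$, then (a) finishes the proof. Otherwise it has type $H_1\times H_2$, where $H_1$ is one of $D_4,\dots,D_8,E_6,E_7$ and $H_2$ is a subdiagram of $A_3$. All families then have group $1$, $\mathfrak S_2$ or $\mathfrak S_3$.

If $H_1\ne D_8$, let $N_z$ be generated by the factor $H_1$ and a maximal torus of $H$ having type $z$ in the factor $H_2$. This is a Levi subgroup of $G$, and
$$R^H_{N_z}(f)=\sum_\eta\eta(z)\,f\otimes R_\eta.\tag{14}$$
Here $\eta$ runs over integer-valued extensions of the $F$-stable irreducible characters of $W(H_2)$, and each $R_\eta$ is irreducible up to sign.

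Up to sign and reparametrisation of $z$, the $\eta$ are the irreducible characters of $1$, $\mathfrak S_2$, $\mathfrak S_2^2$, $\mathfrak S_3$ or $\mathfrak S_4$. These character tables show:

$(*)$ Each $\eta$ takes a value $\pm1$, and the functions $\pm\eta$ are pairwise incongruent modulo $4$.

### Almost characters of type $D_4$

Let $R$ be such an almost character of $H^F$. The Fourier matrices of $\mathfrak S_2$ and $\mathfrak S_3$ show that, after scaling $R$, some irreducible $\psi$ has non-uniform part $\frac12R$. Choose $R'$ and $\psi'$ in the same way for a subgroup $N$ as in (c). Since $\langle(\Psi-1)R_N^H\psi',\psi\rangle$ is an integer,
$$\langle R_N^HR',\ \Psi^{-1}R-R\rangle\in4\mathbb Z.\tag{15}$$

Suppose $H_1\ne D_8$. Write $R=R'\otimes R_\eta$. By (b), $\Psi^{-1}R=\bar\xi\,R''\otimes R_{\eta'}$ with $|\xi|=1$. By (14) and (15),
$$\xi\langle R',R''\rangle\,\eta'(z)-\eta(z)\in4\mathbb Z\quad\text{for all }z.$$
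Taking $z$ with $\eta(z)=\pm1$ gives $R''=R'$ and $\xi=\pm1$. Then $(*)$ gives $\xi\eta'=\eta$. So $\Psi R=R$.

Suppose $H_1=D_8$. Then $H$ is split and $\mathcal W_s=W(B_4)$. Take $N$ split of type $D_7$, with relative Weyl group $W(B_3)$. Restriction from $W(B_4)$ to $W(B_3)$ is multiplicity free. So the number in (15) has modulus at most $2$, and must vanish. A bipartition of $4$ is determined by the set of bipartitions obtained from it by removing a box. By (a) and (b), again $\Psi R=R$.

### Almost characters of type $E_6[\theta^{\pm1}]$

Here $H_2$ is a subdiagram of $A_2$, so $|\eta(z)|\le2$. Let $\psi'$ be the special character in an $\mathfrak S_3$-family of $H_1$. Its component of these two types is $\frac13(R_1+R_2)$, where $R_1,R_2$ are the two almost characters, suitably scaled. We have shown that $\Psi$ fixes the other components of $R^H_{N_z}\psi'$.

Pairing $(\Psi-1)R^H_{N_z}\psi'$ with $\psi'\otimes R_\eta$ gives
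$$\sum_{j=1}^2\big\langle R^H_{N_z}(R_1+R_2),\ \Psi^{-1}(R_j\otimes R_\eta)\big\rangle-2\eta(z)\in9\mathbb Z .$$
By (b) and (14), each summand, as a function of $z$, is either zero or $\xi\eta'(z)$ with $|\xi|=1$. The expression therefore has modulus at most $8$, and must vanish. Comparing norms as functions of $z$ shows that both summands equal $\eta(z)$.

So $\Psi$ either fixes or interchanges $R_1\otimes R_\eta$ and $R_2\otimes R_\eta$. The interchange merely transposes the two complex conjugate characters in that family.

### The exceptional family

If $H$ has type $E_7$, it is a Levi subgroup of $G$. Changing the signs of both $R_+$ and $R_-$ permutes the four characters of the family. So (9) and (13) show that $\Psi\psi$ is a virtual character for each of them. It has norm $1$ and the same uniform projection as $\psi$, so it is irreducible.

It remains to treat $H=E_7A_1$. Here $p$ is odd, $\mathcal L$ has order $2$, and $\mathcal W_s=\mathcal W=\{1,z\}$, where $z$ is the reflection in the highest root $\alpha_0$.

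Fix one of the two $E_7$ types. The complex induced from $\mathcal E\otimes\mathcal L$ is $A_1^{\mathcal L}\oplus A^{\mathcal L}_{\rm sgn}$. Because of the sign in the definition of $f_{L,\lambda}$, the characteristic function of $A_1^{\mathcal L}$ in (12) is $\Psi(R_\pm\otimes\mathrm{St})$.

**Claim.** *$A_1^{\mathcal L}$ belongs to the family of $R_\pm\otimes\mathrm{St}$.*

*Proof.* By (b) and the cases already treated, $A_1^{\mathcal L}$ matches one of the $R_\pm\otimes R_\eta$, with $\eta\in\{1,\mathrm{sgn}\}$. Put $w=c_Jz$. By (1) and (3), the coefficient of $A_1^{\mathcal L}$ in $K_w^{\mathcal L}$ is $\eta(z)$.

The element $-w$ lies in the class $E_6(a_1)$, on which $\phi_{4096,11}$ and $\phi_{4096,12}$ both take the value $1$. By Theorem B and (1), the coefficient of the unipotent sheaf $A_1$ in $K_w^{\overline{\mathbb Q}_\ell}$ is
$$\tfrac12(\phi_{4096,11}-\phi_{4096,12})(w)=-1.$$
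It suffices to show that these two coefficients are equal.

The centraliser of the element $s_0$ of order $4$ contains a subsystem $2A_3+2A_1$, so it has type $D_5A_3$. Let $y$ be a regular element with semisimple part $s_0$.

Suppose $ts_0$ is conjugate to $s_0$, with $t\in Z(L)$. Every Levi subsystem $2A_3+A_1$ of $D_5+A_3$ is orthogonal to a root of $D_5+A_3$. For $C_L(s_0)\subset C_G(ts_0)$, this root must be $\pm\alpha_0$. So $\alpha_0(t)=1$, and $t$ is trivial in $D$. The fibre of $\nu$ over the class of $y$ is therefore $\{1\}$.

As in (7), the induced complex restricts to $\nu_*\mathcal L$ on $S$. Hence $A_1^{\mathcal L}$ has a one-dimensional stalk at $y$, in degree $0$, and $A^{\mathcal L}_{\rm sgn}$ has zero stalk there. The same holds for $A_1$ and $A_{\rm sgn}$.

Since $p$ is good for $D_5A_3$, the unipotent part of $y$ lies in $C_G(y)^\circ$. So $s_0$ acts on these stalks by the scalar $\omega\in\{\pm i\}$ of (F1). No other constituent of $K_w^{\mathcal L}$ or $K_w^{\overline{\mathbb Q}_\ell}$ with scalar $\omega$ is non-zero at $y$, because the sheaves $E_8[\pm i]$ have support of codimension $10$. The two coefficients are thus the Euler characteristics of the $\omega$-eigenspaces of $s_0$ on $(K_w^{\mathcal L})_y$ and on $(K_w^{\overline{\mathbb Q}_\ell})_y$.

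Both stalks are isotypic components, for the action of $T^w$, of $H_c^*(\tilde X)$, where
$$\tilde X=\{gU:g^{-1}yg\in U\dot wU\}.$$
The group $T^w$ has order $\det(1-w)=4$. It consists of $1$ and the involutions $\alpha^\vee(-1)$, for $\alpha$ in the subsystem $A_2$ fixed by $-w$. These involutions have centraliser $E_7A_1$, which does not contain $D_5A_3$. So no non-trivial power of $s_0$ is conjugate into $T^w$.

It follows that $\langle s_0\rangle\times T^w$ acts freely on $\tilde X$. Its order $16$ is prime to $p$, so the alternating sum of the $H^j_c(\tilde X)$ is a multiple of its regular representation [DL, 3.2]. All simultaneous eigenspaces therefore have the same Euler characteristic. Hence $\eta(z)=-1$. ∎

By the claim and (b), $\Psi$ preserves the span of each of the two remaining families. Let $\psi$ lie in the exceptional family, and let $L$ be split of type $E_7$. Then
$$\Psi(\psi\otimes1)+\Psi(\psi\otimes\mathrm{St})=R_L^G(\hat s\psi)$$
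is a character. The two summands lie in different families, so each is a character of norm $1$.

Thus $\Psi$ permutes the unipotent characters in all cases, which proves Theorem C. ∎
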